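\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Kh}{\widehat{\mathbb{K}}}
\newcommand{\D}{\mathcal{D}_q}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\dd}{\mathfrak{d}}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Ax-Schanuel theorem \& Askey-Wilson operator]{An Ax-Schanuel theorem for $q$-difference and Askey-Wilson divided difference equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

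\begin{abstract}
We prove an Ax-Schanuel theorem, with derivatives of all orders, for the solutions of linear $q$-difference equations with rational coefficients, where $0<|q|<1$. When such functions are evaluated at arbitrary analytic arguments, the transcendence degree of their values and derivatives falls below the expected bound only if there is an identity in one variable between functions of the form $f(cz^a)$. Nothing is assumed about the order, the Galois group or the singularities of the equations, and divergent series solutions are included. It follows that a meromorphic solution of a linear Askey-Wilson divided difference equation obeys the Ax-Schanuel inequality unless it is built from theta functions, as the functions in the kernel of the Askey-Wilson operator are.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We fix a complex number $q$ with $0<|q|<1$. The divided difference operator $\D$ of Askey and Wilson \cite{AW} governs a large part of the theory of basic hypergeometric series. Chiang and Feng \cite{CF} attached to it a Nevanlinna theory in which the products
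\[
\phi_\infty(x;a)=(ae^{i\theta};q)_\infty(ae^{-i\theta};q)_\infty,\qquad
(z;q)_\infty=\prod_{k\ge0}(1-q^kz),\qquad x=\cos\theta,
\]
count as free of zeros and poles. These products take over the part of the exponential function, and quotients of theta functions take over that of the constants. The Picard theorem of \cite{CF}, and the description of $\ker\D$ given there, exclude certain identities between such products and explain others. One is led to ask which identities can be satisfied at all by these products and, more generally, by solutions of linear equations in $\D$.

For the exponential function the answer is due to Ax \cite{Ax}. If $u_1,\dots,u_n$ are holomorphic on a polydisc and linearly independent over $\mathbb{Q}$ modulo constants, then
\[
\trdeg \C(u_1,\dots,u_n,e^{u_1},\dots,e^{u_n})\ge n+\rank u .
\]
Here transcendence degrees are taken over $\C$, and $\rank u$ is the generic rank of the Jacobian matrix. Thus the graph of the exponential meets algebraic varieties in the expected dimension unless its functional equation intervenes.

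In this paper we prove the corresponding theorem for all linear $q$-difference equations. Call two non-constant functions $u,v$ \textit{linked} if $u^av^b$ is constant for some non-zero integers $a,b$. The following is a consequence of our main result, Theorem \ref{T:main}.

\textit{Let $f_1,\dots,f_n$ be transcendental meromorphic functions in $\C$, each satisfying a linear $q$-difference equation with polynomial coefficients. Let $u_1,\dots,u_n$ be non-constant holomorphic functions, no two of which are linked. Then for every $m\ge0$}
\begin{equation}\label{E:AS}
\trdeg \C\big(u_i,\ f_i(u_i),\ f_i'(u_i),\dots,f_i^{(m)}(u_i):\ 1\le i\le n\big)\ge n(m+1)+\rank u .
\end{equation}
Equality holds when $u_{i+1}=f_i(u_i)$. Theorem \ref{T:main} also allows linked arguments, and gives a necessary and sufficient condition for \eqref{E:AS} to hold for all $m$.

Our first example is Ramanujan's entire function
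\[
f(z)=\sum_{k\ge0}\frac{q^{k^2}z^k}{(1-q)\cdots(1-q^k)},\qquad f(z)=f(qz)+qzf(q^2z),
\]
whose values at $1$ and $q$ are the two Rogers-Ramanujan series. Taking the arguments $z$, $z+1$ and $f(z)$ in \eqref{E:AS}, we find that $z$ and all the functions $f^{(l)}(z)$, $f^{(l)}(z+1)$, $f^{(l)}(f(z))$ are algebraically independent.

A second example is the generating function $1/\phi_\infty(x;t)$ of the continuous $q$-Hermite polynomials. We show in \S\ref{S:appl} that it obeys the analogue of \eqref{E:AS} in the variable $x$ exactly when $t^2\notin q^{\Z}$.

A third example shows why linked arguments are special. The theta function $(z;q)_\infty(q/z;q)_\infty$ satisfies an algebraic differential equation. Hence \eqref{E:AS} fails for $f_1=f_2=(z;q)_\infty$, $u_1=z$, $u_2=q/z$ and large $m$.

Ax's theorem has been extended to elliptic functions \cite{BK}, to the modular function \cite{PT}, to Shimura varieties \cite{MPT} and to uniformisers of geometric structures \cite{BCFN}. All these functions satisfy algebraic differential equations, and the proofs use them. Our $f_i$ satisfy none, by a theorem of Adamczewski, Dreyfus and Hardouin \cite{ADH}. That theorem is the case $n=1$ of the statement above, and we use it to pass from Theorem \ref{T:main} to that statement. The Galois theory of Hardouin and Singer \cite{HS} describes the differential relations at arguments $cz^a$, and \cite{ADHW} treats solutions belonging to two commuting operators. These methods need a difference operator acting on all the functions concerned, and there is none for general $u_i$. For Euler's gamma function, a statement of Ax-Schanuel type was conjectured by Eterovi\'c and Padgett \cite{EP}, and related results appear in \cite{DP}, \cite{EPZ}. We know of no earlier proof of \eqref{E:AS} even for $(z;q)_\infty$ and algebraic arguments.

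The proof is an induction on $n$, carried out for formal as well as analytic germs. The key step is that a counterexample persists when its arguments degenerate at different speeds, provided that colliding arguments are merged by divided differences. This forces a smallest counterexample to be a curve, and an analytic one to be algebraic. Divergent series are removed by a derivation which records the asymptotics of their coefficients. Algebraic curves are excluded by translating the theta functions in the connection matrix.

Several tools come from elsewhere. The use of Lie derivatives in \S\ref{S:I} is Ax's. The asymptotic derivation is a version of Bender's theorem \cite{Be} in the form suggested by Borinsky \cite{Bo}, and is a counterpart of the $q$-alien derivations of Ramis and Sauloy \cite{RS}. For differential equations, Rolin, Sanz and Sch\"afke \cite{RSS} used divergence to separate different arguments. That values of the connection matrix produce Galois symmetries was shown by Etingof \cite{Et}.

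The plan is the following. In \S\ref{S:hol} we collect the local theory of $q$-difference equations. The main theorem is stated in \S\ref{S:I} and reduced there to a finiteness theorem. Divergent series, algebraic arguments and degenerations are treated in \S\ref{S:div}, \S\ref{S:alg} and \S\ref{S:deg} respectively, and the proof is completed in \S\ref{S:II}. Applications to the Askey-Wilson operator are given in \S\ref{S:appl}.

\section{Askey-Wilson operator and $q$-holonomic functions}\label{S:hol}

For $y(x)$ meromorphic in $\C$, put $\breve y(z)=y\big((z+1/z)/2\big)$. The Askey-Wilson operator and the averaging operator are
\[
\D y=\frac{\breve y(q^{1/2}z)-\breve y(q^{-1/2}z)}{(q^{1/2}-q^{-1/2})(z-1/z)/2},\qquad
\mathcal{A}_qy=\frac{\breve y(q^{1/2}z)+\breve y(q^{-1/2}z)}{2}.
\]
A linear equation in these operators is a $q^{1/2}$-difference equation for $\breve y$, so we work in the variable $z$ until \S\ref{S:appl}. We write $\sigma f(z)=f(qz)$ and $\partial=z\,d/dz$. The fields of convergent and formal Laurent series are $\K=\C(\{z\})$ and $\Kh=\C((z))$, and $F\langle\,\cdot\,\rangle$ is the differential field generated over $F$. We fix a value of $\log q$.

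\begin{definition}
A meromorphic function on $\C^*$, or an element of $\Kh$, is \textit{$q$-holonomic} if it satisfies a non-trivial equation $\sum_j a_j(z)f(p^jz)=0$, where $a_j\in\C[z]$ and $p^k=q^l$ for some integers $k,l\ge1$.
\end{definition}

This property is preserved by sums, products, $\partial$ and substitutions $z\mapsto cz^a$. A solution of an equation with base $p$ also satisfies one with base $p^j$. So, after renaming the base, finitely many $q$-holonomic functions or series are components of solutions of one system
\begin{equation}\label{E:system}
\sigma y=Ay,\qquad A\in GL(\C(z)).
\end{equation}

For $\mu\in\Z$ and $\lambda\in\C^*$, let $\E_{\mu,\lambda}$ be the space of meromorphic functions on $\C^*$ killed by a power of $z^{-\mu}\sigma-\lambda$. We call such functions \textit{homogeneous}. Each $\E_{\mu,\lambda}$ is stable under $\partial$, and the sum $\E$ of these spaces is a graded ring. For $\psi\in\E_{\mu,\lambda}$ we have
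\begin{equation}\label{E:theta}
\psi(q^kz)=q^{\mu k(k-1)/2}z^{\mu k}\lambda^k\sum_{j<J}k^j\psi_j(z)\qquad(k\in\Z),
\end{equation}
where $\psi_0=\psi$ and the poles of the $\psi_j$ lie in finitely many orbits of $q^\Z$. Let $\vartheta(z)=(z;q)_\infty(q/z;q)_\infty$. Then $\psi$ is $\vartheta(z)^{1-\mu}/\vartheta((-1)^\mu\lambda z)$ times a polynomial in $\partial\vartheta/\vartheta$ with $\sigma$-invariant, that is elliptic, coefficients. Hence finitely many elements of $\E$ generate a differential field of finite transcendence degree.

A non-zero exponential polynomial $\phi(k)=\sum P_\rho(k)\rho^k$ has a rational generating function, so that
\begin{equation}\label{E:root}
\limsup_{k\to\infty}|\phi(k)|^{1/k}=\max\{|\rho|:\ P_\rho\ne0\}.
\end{equation}

We need two facts from the local theory; see \cite[Chapters 2 and 3]{RSZ}, where $q$ is replaced by $1/q$.

\smallskip
(I) After a substitution $z\mapsto z^r$, which replaces $q$ by $q^{1/r}$, there is $G\in GL(\K)$ such that $\sigma(G)^{-1}AG$ is upper triangular with diagonal blocks $z^{\mu_j}C_j$. Here $\mu_1>\mu_2>\cdots$ are integers and the $C_j$ are constant. If $A_0$ is the block diagonal part, there is a block unipotent upper triangular matrix $\widehat U$ over $\Kh$ such that $\widehat Y=G\widehat U$ satisfies
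\begin{equation}\label{E:gauge}
\sigma\widehat Y=A\widehat YA_0^{-1}.
\end{equation}
The same holds at $\infty$ in the variable $1/z$. We call \eqref{E:system} \textit{prepared} when the substitution has been made for both points. Its solutions over $\Kh$ are products of $\widehat Y$ with vectors of Laurent polynomials.

(II) In a difference module over $\Kh$, say that a vector \textit{has slope} $\mu\in\Z$ if it is killed by a non-zero polynomial in $z^{-\mu}\sigma$ with constant coefficients. Suppose the module is spanned by vectors whose slopes lie in a given set of integers. Then so is every submodule. Moreover, if $\C(z)\subset F\subset\Kh$, the $F$-span of all vectors of integer slope is an $F$-form of the module. Both assertions follow from the formal classification, since in a normal form $A_0$ such vectors have Laurent polynomial coordinates.
\smallskip

The matrix $\widehat Y$ usually diverges. The next theorem realises it by functions in a way that respects differentiation. It is proved in Appendix \ref{S:app}.

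\begin{theorem}\label{T:real}
For each $c\in\C^*$ there is a $\K$-embedding $\mathcal S_c$ of $\K\langle\widehat Y\rangle$ in the field of germs of functions meromorphic in a punctured neighbourhood of $0$, which commutes with $\sigma$ and $\partial$ and has the following property. For every compact $W\subset\C^*\setminus cq^\Z$, the function $\mathcal S_ch$ has the asymptotic expansion $h$ as $z\to0$ in $q^{\Z}W$.
\end{theorem}

A \textit{chart} is a pair $\alpha=(b,c)$ with $b\in\{0,\infty\}$ and $c\in\C^*$. Let $Y_\alpha$ be the matrix $\mathcal S_c\widehat Y$ formed at $b$. It is meromorphic on $\C^*$ by \eqref{E:gauge}. Put $K_\alpha=\C(z)\langle Y_\alpha\rangle$. Equation \eqref{E:gauge} also shows that
\begin{equation}\label{E:conn}
Y_\alpha^{-1}Y_{\alpha'}\ \text{ and }\ Y_\alpha^{-1}y\ \text{ have entries in }\E
\end{equation}
for all charts $\alpha,\alpha'$ and every solution $y$ of \eqref{E:system} meromorphic on $\C^*$.

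\section{Ax-Schanuel theory -- Part I: Preliminaries}\label{S:I}

Being linked is an equivalence relation. The members of a finite class generate a cyclic group modulo constants, so they can be written as $u_i=c_iw^{a_i}$, where $w$ is a monomial in them and $a_i\in\Z\setminus\{0\}$.

\begin{theorem}\label{T:main}
Let $f_1,\dots,f_n$ be $q$-holonomic functions, and let $u_1,\dots,u_n$ be non-constant zero-free holomorphic functions on a polydisc. The following are equivalent.
\begin{enumerate}
\item[(a)] The inequality \eqref{E:AS} holds for every $m\ge0$.
\item[(b)] For each class $u_i=c_iw^{a_i}$ $(i\in I)$ of linked arguments, the functions $f_i(c_iz^{a_i})$ $(i\in I)$ are differentially independent over $\C(z)$.
\end{enumerate}
The same holds, with the $a_i$ taken positive, if the $f_i$ are $q$-holonomic formal series and the $u_i$ are non-zero formal power series in several variables without constant term.
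\end{theorem}

To count relations we use the spaces $\Omega_K$ of K\"ahler differentials over $\C$. Suppose fields $K_1,\dots,K_n$ are embedded in a field $L$ by maps $h\mapsto h(u_i)$. A \textit{relation} is an element $(\omega_i)$ of the kernel of
\[
\bigoplus_i L\otimes_{K_i}\Omega_{K_i}\longrightarrow\Omega_L ,
\]
and the \textit{excess} is the dimension of this kernel. For fields of finite transcendence degree, it equals $\sum\trdeg K_i$ minus the transcendence degree of the compositum. It depends only on the polynomial identities between the elements $h(u_i)$. We call $u$ \textit{exceptional} for $(K_i)$ if the excess is infinite.

Enlarging $K_i$ to $K_i'$ does not lower the excess, and raises it by at most $\trdeg(K_i'/K_i)$. So in proving finiteness we may enlarge the fields freely, and we may remove extensions of finite transcendence degree. In particular we may substitute $z\mapsto cz^a$ in any $K_i$, replacing $u_i$ by $(u_i/c)^{1/a}$.

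If the $K_i$ are differential fields containing $\C(z)$, we call $dh-h'dz$ the \textit{contact form} of $h\in K_i$. A \textit{contact relation} is a relation whose components are combinations of contact forms. These have codimension at most $n$ among all relations.

The local coordinate at $b\in\mathbb P^1$ is $z-b$, or $1/z$ if $b=\infty$. A \textit{holonomic field at} $b$ is a differential field generated over $\C(z)$ by finitely many $q$-holonomic functions if $b\in\C^*$, and by finitely many $q$-holonomic formal series in the local coordinate if $b\in\{0,\infty\}$. We regard its elements as Laurent series in the local coordinate.

Let $z_1,\dots,z_n$ be the local coordinates at $b_1,\dots,b_n$. A \textit{formal germ} at $(b_i)$ is a prime ideal $\mathfrak P$ of $\C[[z_1,\dots,z_n]]$ containing no $z_i$. Its dimension is that of the quotient ring. We write $t_i$ for the class of $z_i$, and put $u_i=b_i+t_i$, or $u_i=1/t_i$ if $b_i=\infty$. Substitution of $t_i$ embeds a holonomic field at $b_i$ in the fraction field $L$ of the quotient.

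\begin{theorem}\label{T:finite}
A formal germ on which no two $u_i$ are linked is not exceptional for any holonomic fields $K_1,\dots,K_n$.
\end{theorem}

The proof occupies \S\S\ref{S:div}--\ref{S:II}.

\subsubsection*{Proof of Theorem \ref{T:main}}
If (b) fails, differentiating the dependence bounds the left side of \eqref{E:AS} by $(n-1)m+O(1)$, so (a) fails.

Assume (b). Put $g_i(z)=f_i(c_iz^{a_i})$, and let $w_i$ be the generator $w$ of the class of $u_i$. The field $L_m$ in \eqref{E:AS} is generated by the $w_i$ and the $g_i^{(l)}(w_i)$ with $l\le m$. Attach to each class the holonomic field generated by its $g_i$. The Taylor series of the distinct generators define a formal germ, whose excess is finite by Theorem \ref{T:finite}.

Let $L$ be the field of meromorphic functions on the polydisc, or of quotients of formal power series. In $\Omega_L$ put
\[
\omega_{il}=d\big(g_i^{(l)}(w_i)\big)-g_i^{(l+1)}(w_i)\,dw_i .
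\]
Choose a directional derivative $\delta$ with all $\delta w_i\ne0$. Its Lie derivative $a\,db\mapsto\delta a\,db+a\,d(\delta b)$ sends $\omega_{il}$ to $(\delta w_i)\,\omega_{i,l+1}$. A linear dependence between the $\omega_{il}$ with highest order $l$ would therefore give dependences with highest orders $l+1,l+2,\dots$. By (b) these would be infinitely many independent relations. So the $\omega_{il}$ are linearly independent.

Those with $l\le m$ lie in $L\otimes\Omega_{L_m}$, a space of dimension $\trdeg L_m$. Pairing with the partial derivatives is a linear map on this space which kills them and has rank at least $\rank u$. This gives \eqref{E:AS}.\qed

\section{Asymptotic derivations of divergent series}\label{S:div}

In this section $L=\C((t))$. For $s\ge0$ and $r>0$, let $\B_{s,r}$ be the Banach algebra of power series $h=\sum h_kt^k$ with norm $\sum|h_k|e^{-sk^2}r^k$. Then $\G_s=\bigcup_r\B_{s,r}[1/t]$ is a differential field, and $\G_0=\C(\{t\})$. For $s>0$ put
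\[
\|h\|_s=\limsup_{k\to\infty}\big(|h_k|e^{-sk^2}\big)^{1/k}.
\]
This is an ultrametric seminorm on $\G_s$, unchanged by non-zero constant factors, and $\|th\|_s=e^{-2s}\|h\|_s$. The separated completion $\N_s$ of $\G_s$ is therefore a Banach space over $L$. Let $\dd_s:\G_s\to\N_s$ be the natural map. We use the same notation for series in $z$.

\begin{lemma}\label{L:der}
\textup{(a)} For $s>0$ the map $\dd_s$ is a derivation.

\textup{(b)} Let $s>0$ and $t_1=ct^ae^{\epsilon}$, with $a\ge1$ and $\epsilon\in\G_s\cap t\C[[t]]$. For $h\in\G_{sa^2}$ we have $h(t_1)\in\G_s$ and
\begin{equation}\label{E:chain}
\dd_s\big(h(t_1)\big)-h'(t_1)\,\dd_st_1=\sum_{j\ge0}\frac{\epsilon^j}{j!}\,\dd_s\big((\partial^jh)(ct^a)\big)=:t_1^*(\dd_{sa^2}h).
\end{equation}
This defines a continuous map $t_1^*:\N_{sa^2}\to\N_s$, semilinear with respect to $z\mapsto t_1$.

\textup{(c)} Let $s\ge0$, and let $\Phi$ be a holomorphic map from a neighbourhood of $0\in\C^p$ to $\B_{s,r}^p$. If $\epsilon\in(t\C[[t]])^p$ satisfies $\Phi(\epsilon)=0$ and $\det\Phi'(\epsilon)\ne0$, then $\epsilon\in\G_s^p$.
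\end{lemma}

\begin{proof}
(a) It suffices to treat power series $g,h$. Write $g=g_1+g_2$ and $h=h_1+h_2$, where $g_1,h_1$ consist of the terms of degree less than $J$. Then $\dd_s(gh)=g_1\dd_sh+h_1\dd_sg+\dd_s(g_2h_2)$. For $J\le j\le k-J$ we have $j^2+(k-j)^2\le k^2-2J(k-J)$. Hence $\|g_2h_2\|_s\le Ce^{-2sJ}$ with $C$ independent of $J$. Now let $J\to\infty$.

(b) Up to a power of $t$, the function $h(ct^ae^w)=\sum\Phi_jw^j$, with $\Phi_j=(\partial^jh)(ct^a)/j!$, is holomorphic in $|w|<1$ with values in $\B_{s,r}$ for small $r$. We may assume that $\epsilon$ has norm less than $1$ in this algebra. Then
\[
h(t_1)=\sum_{j<J}\Phi_j\epsilon^j+\epsilon^J\Psi_J,\qquad \Psi_J\in\B_{s,r}.
\]
Since $\|\Psi_J\|_s\le1/r$, part (a) gives $\dd_s(\epsilon^J\Psi_J)\to0$. So $\dd_s(h(t_1))=\sum\epsilon^j\dd_s\Phi_j+t_1h'(t_1)\dd_s\epsilon$. The case $h=z$ gives $\dd_st_1=t_1\dd_s\epsilon$, and \eqref{E:chain} follows. Continuity holds because $\|\Phi_j\|_s^a=|c|\,\|h\|_{sa^2}$. The left side of \eqref{E:chain} shows that $t_1^*(z\xi)=t_1\cdot t_1^*\xi$.

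(c) Let $d$ be the order of $\det\Phi'(\epsilon)$, and let $\epsilon_0$ be the truncation of $\epsilon$ at degree $2d+1$. Substitute $\epsilon=\epsilon_0+t^{d+1}y$ in $\Phi(\epsilon)=0$ and multiply by $t^{-d-1}\Phi'(\epsilon_0)^{-1}$. The result has the form $y=t\Psi(y)$, with $\Psi$ holomorphic near $0$ and taking values in $\B^p_{s,r}$ after $r$ is decreased. For small $r$ the contraction principle gives a solution in $\B_{s,r}^p$, and the formal solution is unique.
\end{proof}

Consider a prepared system, and let $F$ be $\C(z)$ or $\K$. Let $R_m$ be the $F$-algebra generated by the entries of the $\partial^l\widehat Y$ with $l\le m$, and put $R=\bigcup R_m$. Every $h\in R$ satisfies a linear $q$-difference equation over $\K$. By a theorem of B\'ezivin \cite{Bez} and Ramis \cite{Ra}, such a series either converges or satisfies $0<\|h\|_s<\infty$ for some $s>0$. We call this $s$ the \textit{order} of $h$, and give convergent series the order $0$.

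Put $\Omega=\Kh\otimes_R\Omega_{R/F}$, and let $\Omega^s$ be the span of the $dh$ with $h\in R\cap\G_s$. For $s>0$, the derivation $\dd_s$ induces a $\Kh$-linear map $\Omega^s\to\N_s$ commuting with $\sigma$. Denote its kernel by $\Omega^s_0$ and its image by $\mathcal I^s$. Let $\mathcal P_s\subset\N_s$ consist of the classes of the series
\[
\sum_{k\ge0}\phi(k)e^{\kappa k^2}z^k,\qquad \kappa=s\,\frac{\log q}{\log|q|},
\]
where $\phi$ is an exponential polynomial.

\begin{lemma}\label{L:stokes}
\textup{(a)} The space $\mathcal I^s$ is spanned by elements of $\mathcal P_s$. Only finitely many orders occur in $R$.

\textup{(b)} For each $s>0$ there is a set $\mathfrak n$ of $F$-derivations of $R$, vanishing on $\Omega_0^s$, with the following property. An element of $\Omega$ annihilated by the Lie algebra generated by $\mathfrak n$ is a combination of differentials of elements of order less than $s$.
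\end{lemma}

\begin{proof}
Put $\mathbf Y=\sum_l\tau^l\partial^l\widehat Y/l!$ and $\varpi=\mathbf Y^{-1}d\mathbf Y$, where $\tau$ is a formal variable. By \eqref{E:gauge},
\[
\sigma\varpi=A_0(ze^\tau)\,\varpi\,A_0(ze^\tau)^{-1}.
\]
The coefficients of the entries of $\varpi$ span $\Omega$, and those in the block $(j,l)$ have slope $\mu_j-\mu_l$. So (II) applies to $\Omega$.

(a) The operator $T=z^{-\mu}\sigma$ multiplies norms in $\N_s$ by $|q|e^{2s\mu}$. A non-zero $\xi\in\N_s$ can therefore have slope $\mu$ only if $2s\mu=-\log|q|$. By (II), $\mathcal I^s$ is spanned by vectors with slopes among the $\mu_j-\mu_l$. Hence it vanishes for all but finitely many $s$, which proves the second assertion.

Let $\xi\ne0$ have slope $\mu$. On series $\sum\phi_ke^{\kappa k^2}z^k$ the operator $T$ acts by $\phi_k\mapsto q^{\mu/2}\phi_{k+\mu}$. If such a series is within $\delta$ of $\xi$, then $\phi_k$ satisfies a fixed recurrence with constant coefficients up to an error $O((2\delta)^k)$. For small $\delta$ it differs by $O((2\delta)^k)$ from an exact solution. The exact solutions form a discrete subgroup of $\mathcal P_s$ by \eqref{E:root}, so $\xi$ is one of them.

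(b) Let $\Omega^-$ be the span of the vectors of slope at most $0$. Let $\mathfrak n$ consist of the linear forms on $\Omega$ which are defined over the $F$-form in (II) and vanish on $\Omega_0^s+\Omega^-$. Such a form is a derivation $X$ with $X\mathbf Y=\mathbf YN$, where $N=X(\varpi)$ is strictly block upper triangular over $F[[\tau]]$. So $\mathfrak n$ preserves $R_m$, and generates on it a finite-dimensional nilpotent Lie algebra $\mathfrak u$ of locally nilpotent derivations.

Let $h\in R$ have order $s'\ge s$. By (II) and the proof of (a), $\Omega^{s'}\cap\Omega^-\subset\Omega_0^{s'}$. Hence $dh$ lies outside the submodule $\Omega_0^{s'}+\Omega^-$. This submodule is defined over $F$ and contains $\Omega_0^s+\Omega^-$, so some $X\in\mathfrak n$ has $Xh\ne0$. Thus every element of the ring of invariants $R_m^{\mathfrak u}$ has order less than $s$.

It remains to see that $\mathfrak u$ spans the derivations of the fraction field of $R_m$ over $R_m^{\mathfrak u}$. Choose a basis $X_1,X_2,\dots$ of $\mathfrak u$ whose initial segments span ideals. Each $X_j$ acts on the common kernel of its predecessors as a locally nilpotent derivation. Either it acts by zero, or its kernel there has transcendence degree one less over $F$. The $X_j$ of the second kind are linearly independent over $R_m$, and their number is $\trdeg(R_m/R_m^{\mathfrak u})$.
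\end{proof}

Now let $t_i=c_it^{a_i}e^{\epsilon_i}$, with $a_i\ge1$ and $\epsilon_i\in t\C[[t]]$. For $i$ in a set $I$ of indices, let $R^{(i)}$ be a ring $R$ as above, all with the same base $q$. For the other indices, let $R^{(i)}$ be a differential field between $\C(z)$ and $\K$. We embed their fraction fields in $L$ by $z\mapsto t_i$, and assume that
\begin{equation}\label{E:distinct}
\text{the series }\eta_i=\epsilon_i/a_i\quad(i\in I)\quad\text{are distinct.}
\end{equation}
This says that no two $t_i$ with $i\in I$ are linked. The \textit{level} is the least $s\ge0$ such that, in every contact relation, each $\omega_i$ is a combination of contact forms of elements of $R^{(i)}\cap\G_{sa_i^2}$. It exists by Lemma \ref{L:stokes}(a).

\begin{theorem}\label{T:descent}
If the level $s$ is positive, then some $\epsilon_i$ does not belong to $\G_s$.
\end{theorem}

\begin{proof}
Suppose all $\epsilon_i\in\G_s$. For $i\in I$, let $\mathcal I_i$ be the space $\mathcal I^{sa_i^2}$ of $R^{(i)}$. We first show that
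\begin{equation}\label{E:inj}
\sum t_i^*:\ \bigoplus_{i\in I}L\otimes_{\Kh}\mathcal I_i\longrightarrow\N_s\quad\text{is injective.}
\end{equation}
For $e^{-2s}<|\lambda|\le1$ and $j\ge0$, write $Z^j\xi_\lambda$ for the class of $\sum k^j\lambda^ke^{\kappa k^2}t^k$. Multiplication by $t^l$ replaces $k^j\lambda^k$ by a constant times $(k-l)^j(\lambda e^{-2\kappa l})^k$. So the $t^lZ^j\xi_\lambda$ form a basis of $\mathcal P_s$ over $\C$. By \eqref{E:root}, the norm of a combination of them is the largest norm of its terms. Hence $\bigoplus_\lambda\C[Z]((t))\,\xi_\lambda$ embeds in $\N_s$.

The map $t_i^*$ is the substitution $z\mapsto c_it^{a_i}$ followed by $\sum_j\eta_i^j(t\,d/dt)^j/j!$. The substitution sends $\mathcal P_{sa_i^2}$ into $\mathcal P_s$. It sends $\Kh$-independent families to $L$-independent ones, as one sees by sorting exponents modulo $a_i$. The second map is given by
\[
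t^lZ^j\xi_\lambda\longmapsto(te^{\eta_i})^l\,e^{\eta_iZ}Z^j\xi_\lambda .
\]
Therefore $t_i^*$ embeds $L\otimes\mathcal I_i$ in $\bigoplus_\lambda e^{\eta_iZ}L[Z]\,\xi_\lambda$. By \eqref{E:distinct} the $e^{\eta_iZ}$ are linearly independent over $L[Z]$, which proves \eqref{E:inj}.

Apply the derivation $\dd_s$ to a contact relation. By \eqref{E:chain} and \eqref{E:inj}, each $\omega_i$ with $i\in I$ has zero image in $L\otimes\mathcal I_i$. Fix such an index, say $i=1$. Let $\mathfrak b$ be the space of derivations $X$ of the fraction field of $R^{(1)}$ over $\C(z)$ such that $\langle\omega_1,X\rangle=0$ for every contact relation. We have shown that $\mathfrak b$ contains the set $\mathfrak n$ given by Lemma \ref{L:stokes}(b) for the order $sa_1^2$.

We claim that $\mathfrak b$ is closed under brackets. An element $X\in\mathfrak b$ defines a linear form on the span of all the contact forms in $\Omega_L$. Extending it to $\Omega_L$ gives a derivation $\widetilde X$ of $L$ with
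\[
\widetilde X\big(h(t_i)\big)=h'(t_i)\,\widetilde Xt_i+\delta_{i1}(Xh)(t_1)
\]
for all $i$ and $h$. Given two such pairs, we evaluate a contact relation on $[\widetilde X_1,\widetilde X_2]$ and obtain
\[
\big\langle\omega_1,[X_1,X_2]\big\rangle+(\widetilde X_2t_1)\big\langle\omega_1,[X_1,\tfrac d{dz}]\big\rangle-(\widetilde X_1t_1)\big\langle\omega_1,[X_2,\tfrac d{dz}]\big\rangle=0 .
\]
The pair $X_2=0$, $\widetilde X_2=d/dt$ shows that $[X_1,d/dz]\in\mathfrak b$ for every $X_1\in\mathfrak b$. The last two terms thus vanish in general, and the claim follows.

By Lemma \ref{L:stokes}(b), $\omega_1$ is a combination of contact forms of elements of order less than $sa_1^2$. The same holds at every index. As there are only finitely many orders, the level is less than $s$, a contradiction.
\end{proof}

\begin{lemma}\label{L:quasi}
Let $u_1,\dots,u_n$ be non-constant germs meromorphic at $t=0$, no two linked. For each $i$ with $u_i(0)\in\{0,\infty\}$, choose a chart $\alpha_i$ at $u_i(0)$. Let $\mathcal Q$ be the ring generated by $\C(\{t\})$ and the fields $K_{\alpha_i}\circ u_i$. For $w$ outside finitely many orbits of $q^\Z$, every non-zero element of $\mathcal Q$ has a non-zero asymptotic expansion in $\C((t))$ along $t=q^kw$, $k\to\infty$.
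\end{lemma}

\begin{proof}
The expansions exist by Theorem \ref{T:real}. Apply Theorem \ref{T:descent} with $F=\K$ and $t_i=u_i^{\pm1}$, adding an index $0\notin I$ with $t_0=t$ and $R^{(0)}=\K$. The $\epsilon_i$ converge, so the level is $0$.

Consider a linear dependence between forms $d(h(t_i))$, $h\in R^{(i)}$, in $\Omega_{L/\G_0}$. In $\Omega_L$ it can be written as a combination of contact forms plus a multiple of $dt$. Evaluation on $d/dt$ shows that this multiple is zero. We obtain a contact relation, whose components therefore vanish modulo $d\K$. So the fields generated by $\G_0$ and the separate rings $R^{(i)}(t_i)$ are algebraically independent over $\G_0$. They are linearly disjoint, because $\G_0$ is algebraically closed in $L$. Also $\G_0$ and $\C((t_i))$ are linearly disjoint over $\C(\{t_i\})$.

Hence the embeddings of Theorem \ref{T:real} combine to a homomorphism on the subring of $L$ generated by these fields. Its image contains $\mathcal Q$, and asymptotic expansion is its inverse.
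\end{proof}

\section{Theta functions and algebraic arguments}\label{S:alg}

We keep the notation of Lemma \ref{L:quasi}, and now write $u_i=t^{a_i}g_i(t)$ with $a_i\in\Z$ and $g_i(0)\in\C^*$. For $\psi\in\E_{\mu,\lambda}$ put
\begin{equation}\label{E:chi}
\nu=\mu a_i^2,\qquad\Lambda(t)=\lambda^{a_i}q^{\mu a_i(a_i-1)/2}g_i(t)^{\mu a_i},\qquad\chi_i(\psi)=\frac{\log|\Lambda(0)|}{\log|q|}.
\end{equation}

\begin{lemma}\label{L:translate}
For each $\tau\in\C$, the identity of $\mathcal Q$ extends to a ring homomorphism with
\[
\psi(u_i)\longmapsto e^{-\chi_i(\psi)\tau}\,\psi(e^{a_i\tau}u_i)
\]
for all $i$ and all homogeneous $\psi$.
\end{lemma}

\begin{proof}
Take a polynomial identity between the $\psi(u_i)$ with coefficients in $\mathcal Q$, and replace each $\psi(u_i)$ by $\psi(w^{a_i}g_i(t))$. By \eqref{E:theta}, each monomial becomes a function $\Phi(t,w)$ such that, for fixed generic $w$,
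\begin{equation}\label{E:Phi}
\Phi(t,q^kw)=q^{\nu k(k-1)/2}w^{\nu k}\Lambda(t)^k\sum_jk^jh_j(t),\qquad h_j\in\mathcal Q,\quad h_0=\Phi(\cdot,w).
\end{equation}
Here $\nu$ and $\Lambda$ are the sum and the product of the data \eqref{E:chi} of its factors. The proposed image of the monomial is $e^{-\chi\tau}\Phi(t,e^\tau t)$, where $\chi=\log|\Lambda(0)|/\log|q|$. This is unchanged when $\Phi$ is multiplied by $w/t$, which multiplies $\Lambda$ by $q$. So we may assume $|q|<|\Lambda(0)|\le1$. Collect the terms with the same $(\nu,\Lambda)$. It suffices to prove that each resulting sum vanishes identically.

Suppose not, and put $t=q^kw$ in the identity. Let $\nu$ be least such that some $h_j$ in \eqref{E:Phi} is non-zero. After division by $q^{\nu k(k-1)/2}w^{\nu k}$, the terms with larger $\nu$ decay faster than any exponential in $k$. Write $\Lambda=\Lambda(0)e^{\eta}$ with $\eta(0)=0$. The remaining terms have an asymptotic expansion in the sequences $k^j(\Lambda(0)q^l)^k$, and its coefficients vanish by \eqref{E:root}. Distinct pairs $(\Lambda(0),l)$ give distinct bases. So for each value of $\Lambda(0)$,
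\[
\sum_{\eta,j}e^{\eta Z}Z^j\,\widehat h_{\eta,j}=0\quad\text{in }\C[Z]((t)),
\]
where the $\widehat h_{\eta,j}$ are the expansions of the corresponding $h_j$. These expansions are then all zero, contrary to Lemma \ref{L:quasi}.
\end{proof}

We shall use the following standard fact, proved by differentiating a shortest linear relation.

\smallskip
$(*)$ \textit{If a set of derivations of a field preserves a subfield, then the subfield and the field of constants are linearly disjoint over their intersection.}

\begin{theorem}\label{T:algebraic}
Let $u_1,\dots,u_n$ be non-constant meromorphic functions on a compact Riemann surface $S$, no two linked. Then $u$ is not exceptional for differential fields generated over $\C(z)$ by finitely many $q$-holonomic functions.
\end{theorem}

\begin{proof}
After passing to a finite cover of $S$, we may assume that all the functions come from one prepared system. Fix $c,c'$ in different orbits of $q^\Z$; they give four charts. Let $E$ be the differential field generated over $\C(z)$ by the homogeneous components of the entries in \eqref{E:conn}, for these charts and the given solutions. It has finite transcendence degree, and $K=K_\alpha E$ does not depend on the chart. We may take $K_i=K$ for all $i$. Let $L$ be the compositum of the fields $K\circ u_i$.

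Let $\mathfrak a$ be the space of derivations $X$ of $K$ with $\langle\omega_1,X\rangle=0$ for every relation. Equivalently, $X$ extends from $K\circ u_1$ to a derivation of $L$ vanishing on the other $K\circ u_i$. Let $K'$ be the field of constants of $\mathfrak a$. By $(*)$, every derivation of $K$ over $K'$ extends in this way, so $\omega_1\in L\otimes\Omega_{K'}$ for every relation. Since the indices play the same role, it suffices to prove that $\trdeg K'<\infty$.

\textit{Step 1: derivations of $L$.} Let $P\in S$ be a zero or pole of some $u_i$. Apply Lemma \ref{L:translate} at $P$ with the charts $(0,c)$ and $(\infty,c)$, and differentiate at $\tau=0$. We get a derivation $D_P$ of $L$ which preserves each $K\circ u_i$. The induced derivation $D_{P,i}$ of $K$ is zero if $a_i=\ord_Pu_i$ is zero. Otherwise
\begin{equation}\label{E:DP}
D_{P,i}K_{\alpha_i}=0,\qquad D_{P,i}\psi=a_i\partial\psi-\chi_i(\psi)\psi\quad(\psi\in E\text{ homogeneous}).
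\end{equation}
The $D_{P,i}$ commute with $\partial$, and on $E$ they commute with each other. Let $D^0$ and $D^\infty$ be the sums of the $D_{P,1}$ over the zeros and over the poles of $u_1$. Brackets with these two derivations preserve $\mathfrak a$, so both preserve $K'$.

\textit{Step 2: $D^0$ and $D^\infty$ commute on $K'$.} Let $D$ be the sum of all the $D_P$, with induced derivations $D_i$. Then $D_1=D^0+D^\infty$. By \eqref{E:conn} and \eqref{E:DP}, the entries of $Y_\alpha^{-1}D_iY_\alpha$ are sums of homogeneous elements of $E$.

Fix a zero $P$ of $u_1$, and put $N_{ij}=(\ad D_{P,i})^jD_i$ for $j\ge1$. These derivations vanish on $E$, and vanish altogether if $a_i=0$. If $a_i\ne0$ they agree with $D_{P,i}^jD_i$ on the entries of $\partial^lY_{\alpha_i}$. So for each $h\in K$ we have $N_{ij}h=\sum h_\gamma D_{P,i}^j\psi_\gamma$, with $h_\gamma\in K$ and homogeneous $\psi_\gamma$ independent of $j$.

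Let $(\omega_i)$ be a relation, and let $\zeta\in S$ lie outside a suitable countable set. It follows that there are finite sums
\[
\Theta_i(\tau)=\sum_\gamma c_\gamma(\zeta)\,e^{-\chi_i(\psi_\gamma)\tau}\,\psi_\gamma\big(e^{a_i\tau}u_i(\zeta)\big)\qquad(a_i\ne0,\ c_\gamma\in L)
\]
with $\Theta_i^{(j)}(0)=\langle\omega_i,N_{ij}\rangle(\zeta)$ for $j\ge1$. Since $(\ad D_P)^jD$ is a derivation of $L$, the sum $\sum_i\Theta_i$ is constant. We show that $\Theta_1$ is constant.

By \eqref{E:theta}, the value at $\tau+k\log q$ of a term with $\psi_\gamma\in\E_{\mu,\lambda}$ is a polynomial in $k$ times
\[
q^{\nu k^2/2}\big(\rho\,e^{\nu\tau}u_i(\zeta)^{\mu a_i}\big)^k,\qquad\nu=\mu a_i^2,
\]
where $\rho$ is independent of $\tau$ and $\zeta$. Distinct sequences of this form are linearly independent over the polynomials. As $u_1$ is linked to no other $u_i$, a term of $\Theta_1$ with $\mu\ne0$ shares its sequence with a term of another $\Theta_i$ for only countably many $\zeta$. Excluding these, we conclude that the terms of $\Theta_1$ with $\mu\ne0$ add up to zero, and we discard them.

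The poles of $\Theta_i$ lie in a translate by $-a_i^{-1}\log u_i(\zeta)$ of a fixed countable set. For $i\ne1$ the function $a_1^{-1}\log u_1-a_i^{-1}\log u_i$ is not constant. So, outside another countable set of $\zeta$, the function $\Theta_1$ has no pole in common with the others, and is therefore entire.

When $\mu=0$ we have $|q|^{\chi_1(\psi)}=|\lambda|^{a_1}$, with $\chi_1(\psi)$ real. Each remaining term thus has a $2\pi i$-periodic modulus, and by \eqref{E:theta} it grows at most polynomially under the shifts by $k\log q$. Apply the maximum principle on the translates of a period parallelogram whose boundary avoids the poles. It shows that $\Theta_1$ is a polynomial. Being bounded on a vertical line, it is constant.

Hence $\langle\omega_1,N_{11}\rangle=0$, that is, $[D_{P,1},D^0+D^\infty]\in\mathfrak a$. Summing over the zeros $P$ of $u_1$ gives $[D^0,D^\infty]\in\mathfrak a$.

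\textit{Step 3: if $h\in K'$ and $D^0h=D^\infty h=0$, then $h$ is rational.} Write $h=H_1/H_2$, where $H_1,H_2$ have the form $\sum h_\gamma\psi_\gamma$ with $h_\gamma\in K_{(0,c)}$ and $\psi_\gamma$ homogeneous. By \eqref{E:DP},
\[
\exp(\tau D^0)\sum h_\gamma\psi_\gamma=\sum h_\gamma(z)\,e^{-\chi_\gamma\tau}\,\psi_\gamma(e^{d\tau}z),
\]
where $d=\deg u_1$ and the $\chi_\gamma$ are real. Since $D^0h=0$, the quotient of the two such expressions equals $h$ for all $\tau$. Put $e^{d\tau}=w/z$ with a generic constant $w$. This writes $h$ as a quotient of finite sums $\sum z^\beta h_\beta$, with distinct $\beta\in[0,1)$ and $h_\beta\in K_{(0,c)}$. By Theorem \ref{T:real}, $h$ is bounded by a power of $|z|$ as $z\to0$ in $q^\Z W$, for each compact $W$ disjoint from $cq^\Z$.

Now repeat Step 1 with $c'$ in place of $c$ at the index $1$ only. The $D_{P,i}$ with $i\ne1$ are unchanged, so $D^0$ changes by an element of $\mathfrak a$. The new $D^0$ also kills $h$, and the same bound holds away from $c'q^\Z$. Hence $h$ is meromorphic at $0$. Likewise it is meromorphic at $\infty$.

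\textit{Step 4.} The field $K$ has transcendence degree at most $\trdeg E$ over the constants of $D^0$, and also over those of $D^\infty$. Let $K''$ be the kernel of $D^0$ in $K'$. By $(*)$, $\trdeg(K'/K'')\le\trdeg E$. By Step 2, $D^\infty$ preserves $K''$, and by Step 3 its constants there are rational. Using $(*)$ again, we get $\trdeg K'\le2\trdeg E+1$.
\end{proof}

\section{Divided differences and degenerations}\label{S:deg}

We consider a valued field $(L,v)$ of one of two kinds.

(F) $L$ is the field of a formal germ, $v$ is a valuation dominating its local ring, and the $K_i$ are holonomic fields.

(A) $L$ is the field of meromorphic functions on a simply connected Riemann surface, the $u_i\in L$ are non-constant with no zeros or poles, and the $K_i$ are differential fields generated over $\C(z)$ by finitely many $q$-holonomic functions. An ultrafilter $\mathcal U$ on the surface, containing all complements of countable sets, is given. The valuation ring consists of the functions bounded on some member of $\mathcal U$. We put $b_i=\lim_{\mathcal U}u_i\in\mathbb P^1$, and let $t_i$ be the local coordinate at $b_i$ evaluated at $u_i$.

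In both cases $v(t_i)>0$. Two indices have the same \textit{speed} if each of $v(t_i),v(t_j)$ is at most an integer multiple of the other.

\begin{theorem}\label{T:speeds}
Assume Theorem \ref{T:finite} for fewer than $n$ arguments. If no two of $u_1,\dots,u_n$ are linked and at least two speeds occur, then $u$ is not exceptional.
\end{theorem}

\begin{proof}
Number the speeds $1,2,\dots$ in order of increasing $v(t_i)$. For an index $i$ of speed $j$, let $\mathcal O_j$ be the valuation ring of all $g$ with $v(g)\ge-Mv(t_i)$ for some integer $M$. Its maximal ideal $\mathfrak m_j$ consists of the $g$ with $v(g)\ge Mv(t_i)$ for all $M$. Let $\overline L_j$ be the completion of $\mathcal O_j/\mathfrak m_j$. The residues $\bar t_i$ of speed $j$ are non-zero, and their powers tend to zero in $\overline L_j$.

We divide the indices of speed $j$ into \textit{clusters}, two indices being in the same cluster when $\bar u_i,\bar u_{i'}$ are linked in $\overline L_j$. In a cluster we have $\bar u_i=c_i\bar w^{a_i}$ for some monomial $w$. After the substitutions $z\mapsto c_iz^{a_i}$, with suitable choices of roots, all members of a cluster have the same $b_i$ and the same $\bar t_i$. In case (F) this requires a finite extension of the local ring and of $v$. The $t_i$ in a cluster remain distinct, since no two $u_i$ are linked. We enlarge the fields of a cluster to a common one.

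In case (A), suppose a cluster has $b_i\in\{0,\infty\}$. We prepare its system, again choosing roots with equal residues. The image of $u_i$ in $\C^*/q^\Z$ has a limit along $\mathcal U$, and we choose a chart $\alpha$ at $b_i$ whose excluded orbit avoids this limit. By \eqref{E:conn} we may replace the field of the cluster by $K_\alpha$, which Theorem \ref{T:real} identifies with a holonomic field at $b_i$.

Each cluster now carries a holonomic field $K$, and we write $h(t_i)$ for the image of $h\in K$ in $L$. We have $v(h(t_i))=\ord(h)\,v(t_i)$. Applying this to the remainders of the series $h$ shows that $h(t_i)$ has residue $h(\bar t_i)$ in $\overline L_j$. Moreover, divided differences at points of the cluster, with repetitions allowed, satisfy
\begin{equation}\label{E:divided}
h[t_{i_0},\dots,t_{i_l}]\equiv h^{(l)}(t_{i_0})/l!\pmod{\mathfrak m_j}.
\end{equation}
In case (F) this holds because the left side is a power series in its arguments divided by a monomial. In case (A) it follows from Cauchy's formula on a circle about $t_{i_0}$ of radius $\delta|t_{i_0}|$, with $\delta$ small and fixed, since inside that circle $h$ is bounded by a power of $|t_{i_0}|$.

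Choose a differential transcendence basis over $\C(z)$ of the field of each cluster, and let $d_i$ be its size for the cluster of $i$. Let $L_m$ be generated by the $t_i$ and the $g^{(l)}(t_i)$, for $g$ in the relevant basis and $l<m$. Each field has finite transcendence degree over the differential field generated by its basis. So it suffices to prove that
\begin{equation}\label{E:count}
\trdeg L_m\ge m\sum d_i-O(1).
\end{equation}

For a cluster with $p$ members, $L_m$ contains a divided difference of $g$ of each order $l<pm$, because each point may be repeated $m$ times. Let $H_j$ be the family of these elements for all clusters of speed $j$, so that $\sum|H_j|=m\sum d_i$.

Pick one $\bar t_i$ from each cluster of speed $j$, and let $A_j\subset\overline L_j$ be the ring of all power series in them. This defines a formal germ with fewer than $n$ arguments, no two linked. By \eqref{E:divided} and the hypothesis, the residues of $H_j$ lie in the fraction field $F_j$ of $A_j$ and have transcendence degree at least $|H_j|-O(1)$.

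Let $r_j$ be the transcendence degree of the residues of $H_1\cup\dots\cup H_j$ in $\overline L_j$. For $j\ge2$, the ring $\mathcal O_{j-1}$ induces a valuation on $\overline L_j$ which has residue field $\mathcal O_{j-1}/\mathfrak m_{j-1}$ and dominates $A_j$. By Abhyankar's inequality \cite{Ab}, its residue field on $F_j$ has transcendence degree at most $\dim A_j\le n$. Elements whose residues are algebraically independent over that residue field are algebraically independent over $F_j$. Therefore
\[
r_j\ge(r_{j-1}-n)+|H_j|-O(1).
\]
Together with $r_1\ge|H_1|-O(1)$, this gives \eqref{E:count}.
\end{proof}

\section{Ax-Schanuel theory -- Part II: Proof of Theorem \ref{T:finite}}\label{S:II}

For $n=1$ the excess is zero. Let $n$ be least such that the theorem fails. By a \textit{counterexample} we mean an exceptional formal germ with $n$ arguments, no two linked.

\subsubsection*{Every counterexample has dimension one}
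Otherwise a minimal prime over $t_1$ in its local ring, having height one, omits some $t_i$. Choose a valuation ring which dominates the local ring and has a prime lying over this one. Then $v(t_1)>Mv(t_i)$ for all $M$, contrary to Theorem \ref{T:speeds}.

\subsubsection*{Every counterexample is cut out by its relations}
Suppose the germ $\mathfrak P$ is exceptional for differential subfields $K_i'\subset K_i$ containing $\C(z)$. Let $\mathcal O$ be the localisation of $\C[[z_1,\dots,z_n]]$ at $\mathfrak P$. In the subring generated by the $h(z_i)$ with $h\in K_i'$, let $\mathfrak p$ be the ideal of elements vanishing on the germ. We claim that
\begin{equation}\label{E:jac}
\text{the Jacobian matrix of $\mathfrak p$ has rank $n-1$ on the germ.}
\end{equation}

Let $\rho$ be this rank. Choose $F_1,\dots,F_\rho\in\mathfrak p$ with a Jacobian minor not vanishing on the germ, say in $z_1,\dots,z_\rho$. Then $\mathcal O'=\mathcal O/(F_1,\dots,F_\rho)$ is a regular local ring, with maximal ideal $\mathfrak m$. The derivations
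\[
X_kF=\det\frac{\partial(F_1,\dots,F_\rho,F)}{\partial(z_1,\dots,z_\rho,z_k)}\qquad(k>\rho)
\]
preserve $\mathfrak p$ and act on $\mathcal O'$. By the Jacobian criterion they separate the elements of $\mathfrak m/\mathfrak m^2$. So one of them lowers the $\mathfrak m$-adic order of any given non-zero element of $\mathfrak m$. The image of $\mathfrak p$ lies in $\mathfrak m$ and is stable under the $X_k$, hence it is zero. Thus $\mathcal O'$ defines a formal germ of dimension $n-\rho$ with the same ideal $\mathfrak p$. This is again a counterexample, so $\rho=n-1$.

\subsubsection*{There is an analytic counterexample}
Let $I$ be the set of $i$ with $b_i\in\{0,\infty\}$. After substitutions and enlargements, we may assume that for $i\in I$ the field $K_i$ is the fraction field of a ring $R^{(i)}$ as in \S\ref{S:div}, with $F=\C(z)$. For $i\notin I$ put $R^{(i)}=K_i\subset\K$. Parametrise the germ by $t_i=c_it^{a_i}e^{\epsilon_i}$, with $\epsilon_1=0$. Condition \eqref{E:distinct} holds. Let $s$ be the level.

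By the definition of the level, the germ is exceptional for the fraction fields of the rings $R^{(i)}\cap\G_{sa_i^2}$. Take $n-1$ equations for these fields as in \eqref{E:jac}, and substitute $z_1=c_1t^{a_1}$ and $z_i=c_it^{a_i}e^{w_i}$ for $i\ge2$. After multiplication by a power of $t$ we obtain a system $\Phi(w_2,\dots,w_n)=0$ as in Lemma \ref{L:der}(c), solved by $(\epsilon_2,\dots,\epsilon_n)$. Its Jacobian determinant is non-zero there, since the kernel of the full Jacobian matrix is spanned by $(dt_i/dt)_i$ and $dt_1/dt\ne0$. Hence all $\epsilon_i\in\G_s$, and Theorem \ref{T:descent} gives $s=0$.

So the $t_i$ converge, and the germ is exceptional for fields of convergent series. For $i\in I$ these series are fixed by $\mathcal S_c$, and thus lie in a field $K_\alpha$. Letting $t$ vary near a small non-zero value, we obtain a germ of an analytic curve in $(\C^*)^n$ which is a counterexample.

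\subsubsection*{Completion of the proof}
Apply \eqref{E:jac} to this analytic germ. After multiplication by holomorphic functions of one variable, the $n-1$ equations become holomorphic on $(\C^*)^n$. So the germ lies in a closed irreducible analytic curve $C\subset(\C^*)^n$, on which all its relations persist. Let $B$ be the set of limit points of $C$ in $(\mathbb P^1)^n\setminus(\C^*)^n$.

Suppose $B$ is infinite, and choose distinct points $b^\nu\in B$ converging to a point $b$. After passing to a subsequence and renumbering, we have $b_1^\nu=b_1\in\{0,\infty\}$ and $b_2^\nu\ne b_2$ for all $\nu$. Let $t_i$ be the local coordinates at $b$. For each $M$, the points of $C$ close to $b^\nu$ with $\nu$ large satisfy
\[
\max_i|t_i|<1/M,\qquad|t_1|<|t_2|^M .
\]
These conditions define a decreasing sequence of non-empty open sets on the universal cover of the normalisation of $C$. Some ultrafilter contains them and all complements of countable sets. It gives a situation (A) with at least two speeds, contrary to Theorem \ref{T:speeds}.

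Hence $B$ is finite. By the theorems of Remmert-Stein and Chow, $C\cup B$ is an algebraic curve. Its normalisation contradicts Theorem \ref{T:algebraic}.\qed

\section{Applications to Askey-Wilson difference equations}\label{S:appl}

We first determine when condition (b) of Theorem \ref{T:main} holds for a single function. We use the theorem of \cite{ADH}: \textit{a $q$-holonomic element of $\C((z))$ which satisfies an algebraic differential equation over $\C(z)$ is rational.} With Theorem \ref{T:main}, applied on a smaller polydisc where the $u_i$ have no zeros, it gives the statement in the Introduction.

Say that a $q$-holonomic function $f$ is of \textit{theta type} if, for some $r\ge1$, the function $f(z^r)$ is a $\C(z)$-linear combination of elements of $\E$, formed with a base $p$ such that $p^k=q^l$ for some $k,l\ge1$. If $\D y=0$, then $\breve y$ is $\sigma$-invariant and so is of theta type.

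\begin{theorem}\label{T:dichotomy}
A $q$-holonomic function satisfies an algebraic differential equation over $\C(z)$ if and only if it is of theta type.
\end{theorem}

\begin{proof}
Sufficiency was noted in \S\ref{S:hol}. For necessity, prepare the system and take a chart $\alpha$ at $0$. By \eqref{E:conn} we can write $f=\sum h_\gamma\psi_\gamma$, where the $h_\gamma\in K_\alpha$ are $q$-holonomic and the $\psi_\gamma\in\E_{\mu_\gamma,\lambda_\gamma}$ are linearly independent over $\C$. Absorbing powers of $z$ beforehand, we may assume that $\chi_\gamma=\log|\lambda_\gamma|/\log|q|$ lies in $[0,1)$.

The homomorphisms of Lemma \ref{L:translate} for $n=1$ and $u_1=t$ commute with $\partial$. So $\sum h_\gamma(z)e^{-\chi_\gamma\tau}\psi_\gamma(e^\tau z)$ satisfies the same differential equation as $f$, for every $\tau$. The functions $e^{-\chi_\gamma\tau}\psi_\gamma(e^\tau z)$ of $\tau$ are linearly independent, as one sees from the shift $\tau\mapsto\tau+2\pi i$. Choosing enough values of $\tau$ and solving for the $h_\gamma$, we find that these are differentially algebraic. By \cite{ADH} their expansions at $0$ are rational, and hence so are the $h_\gamma$.
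\end{proof}

By a \textit{linear Askey-Wilson equation} we mean $\mathcal Ly=0$, where $\mathcal L$ is a non-zero element of the algebra of operators generated by $\D$, $\mathcal A_q$ and multiplication by rational functions of $x$. The second-order equation of \cite{AW}, with arbitrary parameters and eigenvalue, is of this kind.

\begin{theorem}\label{T:AW}
Let $y_1,\dots,y_n$ be meromorphic solutions in $\C$ of linear Askey-Wilson equations, with no $\breve y_i$ of theta type. Let $x_i=\cos\theta_i$, where the $\theta_i$ are non-constant holomorphic functions on a polydisc. Suppose that $a\theta_i+b\theta_j$ is non-constant whenever $i\ne j$ and $a,b$ are non-zero integers. Then for every $m\ge0$
\[
\trdeg\C\big(x_i,\ y_i(x_i),\dots,y_i^{(m)}(x_i):\ 1\le i\le n\big)\ge n(m+1)+\rank x .
\]
\end{theorem}

\begin{proof}
The $\breve y_i$ are $q$-holonomic, and no two of the $u_i=e^{i\theta_i}$ are linked. Condition (b) of Theorem \ref{T:main} holds by Theorem \ref{T:dichotomy}. The field in \eqref{E:AS} for $f_i=\breve y_i$ is an algebraic extension of the field above.
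\end{proof}

\begin{example}
Consider $y(x)=\prod_j\phi_\infty(x;a_j)^{m_j}$, with $a_j\in\C^*$ and $m_j\in\Z$. These are the basic functions of \cite{CF} having $0$ and $\infty$ as Askey-Wilson Picard values. The quotient $\D^2y/y$ is rational, so $y$ solves a linear Askey-Wilson equation. Put $\varphi(z)=\sum_{k\ge0}q^kz/(1-q^kz)^2$. Since $\varphi(z)+\varphi(q/z)$ is elliptic, $-\partial^2\log\breve y$ differs by an elliptic function from
\[
\sum_jm_j\big(\varphi(a_jz)-\varphi(qz/a_j)\big).
\]
This function is $q$-holonomic and meromorphic in $\C$. It is rational if the divisor $\sum m_j([a_j]-[1/a_j])$ on $\C^*/q^\Z$ is zero, and has infinitely many poles otherwise. By \cite{ADH} and Theorem \ref{T:dichotomy}, $\breve y$ is of theta type exactly when this divisor is zero. That is the case for the kernel functions of \cite{CF}, whose parameters come in pairs $a,q/a$. For $1/\phi_\infty(x;t)$ it is the case exactly when $t^2\in q^\Z$.
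\end{example}

\begin{theorem}
Let $f_1,\dots,f_n$ be $q$-holonomic functions, none of theta type. Let $u_1,\dots,u_n$ be non-constant zero-free holomorphic functions on a disc, no two linked, each satisfying an algebraic differential equation. Then the functions $f_i\circ u_i$ are differentially independent over $\C(z)$.
\end{theorem}

\begin{proof}
The field $\C(z)\langle u_1,\dots,u_n\rangle$ has finite transcendence degree. Over it, the $f_i^{(l)}(u_i)$ with $l\le m$ generate the same field as the $(f_i\circ u_i)^{(l)}$ with $l\le m$. A differential dependence would bound the left side of \eqref{E:AS} by $(n-1)m+O(1)$.
\end{proof}

Taking $u_i=z+c_i$ with distinct $c_i$, we see that such a function satisfies no algebraic differential-difference equation with constant shifts.

\section{Concluding remarks}

The Picard theorem of \cite{CF} sets apart the theta quotients in $\ker\D$ as the exceptional functions of the Askey-Wilson calculus. Theorems \ref{T:dichotomy} and \ref{T:AW} show that theta functions are also the only exceptions to the Ax-Schanuel inequality, among all solutions of linear Askey-Wilson equations. For linked arguments, Theorem \ref{T:main} reduces the question to a single $q$-difference system, where the Galois theory of \cite{HS} applies.

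Our proof uses the elliptic curve $\C^*/q^\Z$ and says nothing when $|q|=1$. It also requires the bases of all the equations to be multiplicatively dependent. It would be interesting to remove this restriction, which would connect Theorem \ref{T:main} with \cite{ADHW}.

\appendix
\section{Proof of Theorem \ref{T:real}}\label{S:app}

Order the entries of $\widehat U$ above the diagonal blocks by their distance from the diagonal. By \eqref{E:gauge}, each entry $y$ satisfies
\begin{equation}\label{E:first}
\sigma y=\lambda z^\mu y+h,\qquad\mu\ge1,
\end{equation}
where $h$ lies in the $\K$-span of $1$ and the earlier entries. Let $F$ be the differential field generated by $\K$ and the earlier entries; it is stable under $\sigma$. Suppose $\mathcal S_c$ has been defined on $F$. Suppose also that, near $0$, the images of the earlier entries have poles only on $cq^\Z$, of bounded order.

If $y\in F$, then $\mathcal S_cy$ satisfies the image of \eqref{E:first}. A pole near $0$ and off $cq^\Z$ would propagate along its orbit, contrary to the asymptotic expansion. The equation also bounds the orders of the poles on $cq^\Z$. So the induction continues.

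Suppose $y\notin F$. We show that the $y_l=\partial^ly$ are algebraically independent over $F$. In $\Omega_{\Kh/F}$ we have $\sigma\,dy_l=\lambda z^\mu(dy_l+l\mu\,dy_{l-1}+\cdots)$. Assume that there is a dependence $dy_l+g\,dy_{l-1}+\dots=0$, and take $l$ least. If $l\ge1$, applying $\sigma$ and comparing gives $\sigma g-g+l\mu=0$, which is impossible in $\Kh$. So $l=0$, and $y$ is algebraic over $F$. The mean of its conjugates is then a solution of \eqref{E:first} in $F$. But \eqref{E:first} has only one solution in $\Kh$, so $y\in F$, a contradiction.

Now consider \eqref{E:first} with $\mathcal S_ch$ in place of $h$, on a small punctured disc. Let $k>\mu$ bound the orders of the poles of $\mathcal S_ch$. Over a small open subset of $\C^*/q^\Z$, we get a solution by prescribing it on one sheet and propagating. It has poles only on $cq^\Z$, of order at most $k$. Two such local solutions differ by a section of a line bundle of degree $k-\mu>0$. Its first cohomology vanishes, so there is a solution $Y$ of this kind on the whole punctured disc.

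Let $y^{[M]}$ consist of the terms of $y$ of degree less than $M$. On $q^\Z W$ near $0$, the difference $r=Y-y^{[M]}$ satisfies $\sigma r=\lambda z^\mu r+O(z^M)$. Since $\mu\ge1$, iteration gives $r=O(z^M)$. Thus $Y$ has the expansion $y$, and by Cauchy's estimates the same holds for the derivatives.

By the algebraic independence above, $\partial^ly\mapsto\partial^lY$ extends $\mathcal S_c$ to $F[y_0,y_1,\dots]$. The extension commutes with $\sigma$ and $\partial$. It is injective because asymptotic expansion is a left inverse, so it passes to $F\langle y\rangle$. This completes the induction.\qed

\end{document}
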